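\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathcal M}
\newcommand{\LG}{\mathcal L_G}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \textit{#2}}

\begin{document}
\title{Optimal Compactness and Global Gauges\\ for Weak Connections in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Petrache and Rivi\`ere defined weak connections in dimension $n\ge5$ by a condition on $4$-dimensional slices, and obtained compactness under a Yang-Mills energy bound in a distance which chooses the gauge slice by slice. We show that the slicing condition is automatic and that compactness holds in global Coulomb gauges: weakly in $W^{1,p}$ for $p<2$ and, for semisimple groups, strongly in $L^q$ for $q<4$. Both ranges are optimal. In a second gauge we prove, for semisimple groups, the endpoint inequality $\|A\|^2_{L^{4,\infty}}\le C(1+\|F_A\|_{L^2})$, with no smallness assumption. We also obtain partial regularity of stationary weak Yang-Mills connections in all dimensions.
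\end{abstract}

\section{Introduction}

In dimension $4$, Uhlenbeck's theorem \cite{U} turns a small Yang-Mills energy into a $W^{1,2}$ bound on the connection in a local Coulomb gauge. In higher dimensions, limits of smooth connections of bounded energy need not be Sobolev connections, and a larger space is required.

Let $M^n$ be a closed connected Riemannian manifold and $G$ a compact connected Lie group. Write its Lie algebra as $\mathfrak g=\fs\oplus\fz$, with $\fs$ semisimple and $\fz$ the centre, and split forms as $A=A_\fs+A_\fz$. The natural domain of the Yang-Mills energy is
\[
\LG(M^n):=\left\{A\in L^2(M^n,T^*M\otimes\mathfrak g):\ F_A:=dA+A\wedge A\in L^2\right\},
\]
where $dA$ is a distribution. Maps $g\in W^{1,2}(M^n,G)$ act on it by $A^g=g^{-1}dg+g^{-1}Ag$. Petrache and Rivi\`ere \cite{PR18}, following their work in dimension $5$ \cite{PR17}, define the space $\mathcal A_G(M^n)$ of \emph{weak connections}. It consists of those $A\in\LG(M^n)$ whose restriction to almost every level set of every $f\in C^\infty(M^n,\R^{n-4})$ has finite energy and is locally gauge equivalent to a $W^{1,2}$ form.

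Their main theorem \cite[Thm.~1.8]{PR18} states that a sequence in $\mathcal A_G(M^n)$ with bounded energy subconverges in a pseudo-distance $\delta_{\rm conn}$. This compares the restrictions of two connections to the slices in $L^2$, with a separate gauge on each slice. It is dominated by the Donaldson distance $d_{\rm conn}(A,A')=\inf_g\|A^g-A'\|_{L^2}$ (for slicing maps normalized by $|df|\le1$), and the reverse comparison is left open there.

We remove the slicing hypothesis and prove convergence in $d_{\rm conn}$ and in stronger norms, up to the optimal exponents. Set
\[
q_G:=4\quad\text{if }\fz=0,\qquad q_G:=\frac{2n}{n-2}\quad\text{if }\fz\ne0 .
\]

\begin{theorem}[Optimal compactness]\label{thm:main}
Let $n\ge5$.
\begin{enumerate}
\item[(i)] $\mathcal A_G(M^n)=\LG(M^n)$.
\item[(ii)] Let $A_j\in\LG(M^n)$ satisfy $\sup_j\|F_{A_j}\|_{L^2}<\infty$. There are $g_j\in W^{1,2}(M^n,G)$ and $A\in\LG(M^n)$ such that $d^*A_j^{g_j}=0$ and, along a subsequence,
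\[
A_j^{g_j}\to A\ \text{ in }L^q\ \ (1\le q<q_G),\qquad A_j^{g_j}\rightharpoonup A\ \text{ in }W^{1,p}\ \ (1<p<2),
\]
and $g_j^{-1}F_{A_j}g_j\rightharpoonup F_A$ in $L^2$.
\item[(iii)] For every $M^n$ and every $G\neq\{1\}$, statement (ii) fails for $q=q_G$. If $\fs\ne0$ it also fails for $p=2$. This remains so without the Coulomb condition.
\end{enumerate}
\end{theorem}

Part (ii) comes from a global version of Uhlenbeck's theorem for arbitrary energy.

\begin{theorem}[Global Coulomb gauges]\label{thm:coulomb}
Let $n\ge4$ and $A\in\LG(M^n)$. There is $g\in W^{1,2}(M^n,G)$ such that $d^*A^g=0$ and, for all $1<p<2$,
\[
\|(A^g)_\fs\|^2_{L^{2p}}+\|A^g\|_{W^{1,p}}\le C(M,G,p)\,(1+\|F_A\|_{L^2}).
\]
\end{theorem}

Although no $L^4$ bound is possible, the exponent $4$ is reached in the Marcinkiewicz space, with quasi-norm $\|f\|_{L^{4,\infty}}=\sup_{\lambda>0}\lambda\,|\{|f|>\lambda\}|^{1/4}$.

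\begin{theorem}[Endpoint estimate]\label{thm:endpoint}
Let $n\ge5$ and $A\in\LG(M^n)$. There is $g\in W^{1,2}(M^n,G)$ such that
\begin{equation}\label{endpoint}
\|(A^g)_\fs\|^2_{L^{4,\infty}}+\|(A^g)_\fz\|_{W^{1,2}}\le C(M,G)\,(1+\|F_A\|_{L^2}).
\end{equation}
\end{theorem}

The growth in $\|F_A\|_{L^2}$ is optimal too (Remark \ref{rmk:growth}). The closest earlier results concern $n=4$ and $G=SU(2)$. There, Petrache and Rivi\`ere \cite{PR14} found a global gauge bounded in $L^{4,\infty}$ by a function of the energy. Wang \cite{W} bounded the $L^2$-minimizing Coulomb gauge in a related space, contained in every $L^q$ with $q<4$. The gauge of Theorem \ref{thm:coulomb} is also the minimizing one. That of Theorem \ref{thm:endpoint} is different, and we do not settle the following question, whose $4$-dimensional form was asked in \cite{PR14}.

\begin{question}
Can \eqref{endpoint} and $d^*A^g=0$ be achieved by the same gauge?
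\end{question}

The method also gives local results. Write $B_r=B(0,r)\subset\R^n$, and consider the Morrey norm $\|f\|_*^2:=\sup_{x,r}r^{4-n}\int_{B(x,r)}|f|^2$ on $\R^n$.

\begin{theorem}[Small Morrey norm]\label{thm:morrey}
Let $n\ge4$. There are $\epsilon_0,C>0$, depending on $n$ and $G$, with the following property. If $A\in\LG(B_1)$ and $\epsilon:=\|1_{B_1}F_A\|_*\le\epsilon_0$, then for some $g\in W^{1,2}(B_1,G)$
\[
d^*A^g=0,\qquad \|1_{B_{1/2}}\nabla A^g\|_*+\|1_{B_{1/2}}|A^g|^2\|_*^{1/2}\le C\epsilon .
\]
\end{theorem}

For $\Omega\subset\R^n$ open, call $A\in\LG(\Omega)$ \emph{stationary Yang-Mills} if $d_A^*F_A=0$ in distributions and the energy is critical under pull-back by compactly supported flows.

\begin{corollary}[Partial regularity]\label{cor:reg}
Let $n\ge4$. A stationary Yang-Mills $A\in\LG(\Omega)$ is locally gauge equivalent to a smooth connection outside a relatively closed set of zero $\mathcal H^{n-4}$ measure.
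\end{corollary}

Such results were proved by Meyer and Rivi\`ere \cite{MR} under an approximability hypothesis, and by Tao and Tian \cite{TT} for admissible connections. Caniato and Rivi\`ere \cite{CR} proved them for weak connections in dimension $5$, with the gauge estimate up to the boundary. Partial regularity for weak connections in general dimension was announced in \cite{PR18}, but we know of no proof in the literature. We use no result from \cite{PR17,PR18,CR}.

\subsection{Structure of the proof}
Section \ref{sec:radial} shows that the estimates for radial gauges hold throughout $\LG$. Section \ref{sec:min} compares minimizing gauges with harmonic maps into $G$ and proves Theorems \ref{thm:coulomb} and \ref{thm:morrey}. Sections \ref{sec:frames} and \ref{sec:endpoint}, which are independent of Section \ref{sec:min}, prove Theorem \ref{thm:endpoint}: we construct a classifying map in $W^{1,4}$ and lift it by a weak-type projection lemma. Section \ref{sec:cpt} proves Theorem \ref{thm:main} and Corollary \ref{cor:reg}.

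\subsection*{List of notations}
\begin{itemize}
\item $G\subset SO(N)$, and matrices carry the Euclidean norm. We often write $F$ for $F_A$.
\item $\nabla_As=ds+As$ for matrix-valued $s$. Thus $|A^g|=|\nabla_Ag|$.
\item $tB$: the ball concentric with $B$ and with $t$ times its radius.
\item $r_0$: a radius below which normal coordinates on $M$ are $2$-bi-Lipschitz.
\item $\MM$: the uncentred maximal operator. $I_\alpha f(x)=\int f(y)\,d(x,y)^{\alpha-n}dy$.
\item $C,c$: positive constants which do not depend on the connection.
\end{itemize}

\section{Radial gauges for $L^2$ connections}\label{sec:radial}

If $\alpha\in L^2$, $d\alpha\in L^1$ and $v\in W^{1,2}\cap L^\infty$, then $d(v\alpha)=dv\wedge\alpha+v\,d\alpha$, as one sees by mollifying $v$. Hence $F_{A^g}=g^{-1}F_Ag$ for $A\in\LG$ and $g\in W^{1,2}$. Since $dA\in L^1$, mollification also gives smooth forms $A_j$, on $M$ or on a closed ball, with
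\begin{equation}\label{approx}
A_j\to A\ \text{ in }L^2,\qquad F_{A_j}\to F_A\ \text{ in }L^1 .
\end{equation}
This weak approximation is enough to pass pointwise estimates to the limit. The averaging of radial gauges in part (b) below goes back to \cite{TT}.

\begin{lemma}\label{lem:radial}
Let $n\ge4$, let $B\subset\R^n$ be a ball of radius $r$, and let $A\in\LG(B)$.
\begin{enumerate}
\item[(a)] There is $g\in W^{1,2}(B,G)$ with $\|A^g\|_{L^2(B)}\le Cr\|F\|_{L^2(B)}$.
\item[(b)] There is $s\in W^{1,2}(B,\R^{N\times N})$ with $|s|\le\sqrt N$ and, almost everywhere,
\[
|\nabla_As|\le CI_1(1_B|F|),\qquad \dist(s,G)\le CI_2(1_B|F|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\ge0$ let $R_yf(x)$ be the integral of $f$ along the segment $[y,x]$. Then
\begin{equation}\label{segments}
\fint_BR_yf(x)\,dy\le CI_1(1_Bf)(x),\qquad \fint_B\|R_yf\|^p_{L^p(B)}\,dy\le Cr^p\|f\|_{L^p(B)}^p\quad(p=1,2).
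\end{equation}
The first bound follows from polar coordinates at $x$. For the second, use Jensen's inequality and integrate $f^p(y+t(x-y))$ first in $x$ if $t\ge\frac12$, and first in $y$ otherwise.

Suppose that $A$ is smooth, and let $P_y(x)\in G$ be parallel transport from $y$ to $x$ along the segment. The form $a=A^{P_y}$ has no radial component about $y$, so $a(x)=\int_0^1t\,\iota_{x-y}F_a(y+t(x-y))\,dt$. Therefore
\begin{equation}\label{radial}
|\nabla_AP_y|\le CR_y|F| .
\end{equation}
Choose $z\in B$ with $\fint_B|\nabla_AP_z|\le Cr\fint_B|F|$, and set $s(x)=\fint_BP_y(x)P_z(y)\,dy$. The bound on $\nabla_As$ follows from \eqref{segments} and \eqref{radial}. Moreover $|P_y(x)P_z(y)-P_z(x)|\le R_y|\nabla_AP_z|(x)$, which gives $\fint_B\dist(s,G)\le Cr^2\fint_B|F|$. The function $\dist(\cdot,G)$ is $1$-Lipschitz and left invariant, so $|d\dist(s,G)|\le|\nabla_As|$. Hence
\[
\dist(s,G)\le Cr^2\fint_B|F|+CI_1I_1(1_B|F|)\le CI_2(1_B|F|).
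\]

For general $A$ take $A_j$ as in \eqref{approx}, with corresponding $s_j$. The potentials $I_\alpha(1_B|F_{A_j}|)$ converge in $L^1(B)$, so the $ds_j$ are equi-integrable. A subsequence converges weakly in $W^{1,1}$ and almost everywhere, and the limit satisfies the bounds in (b). These bounds imply $ds\in L^2$.

By \eqref{segments} we may also choose a subsequence and a point $y$ such that $R_y|F_{A_j}|\to R_y|F|$ in $L^1$ and $\|R_y|F|\|_{L^2}\le Cr\|F\|_{L^2}$. The same limiting argument, applied to \eqref{radial}, gives (a).
\end{proof}

In normal coordinates the lemma applies to balls of radius at most $r_0$ in $M$.

\subsection*{Reduction to simply connected groups}
We have $F_A=F_{A_\fs}+dA_\fz$. Let $\widetilde G$ be the compact simply connected group with Lie algebra $\fs$, and $Z$ the connected centre of $G$. Gauges coming from $\widetilde G\to G$ change only $A_\fs$, and $Z$-valued gauges change only $A_\fz$.

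On $M$ take the Hodge decomposition $A_\fz=d\xi+\beta+\omega$, with $\omega$ harmonic, $d^*\beta=0$ and $\|\beta\|_{W^{1,2}}\le C\|dA_\fz\|_{L^2}$. The gauge $e^{-\xi}$ removes $d\xi$. The harmonic forms of the type $z^{-1}dz$, with $z\in C^\infty(M,Z)$, form a cocompact lattice among the $\fz$-valued harmonic forms. So a further gauge achieves
\begin{equation}\label{centre}
d^*A_\fz=0,\qquad\|A_\fz\|_{W^{1,2}}\le C(1+\|F\|_{L^2}).
\end{equation}
In Sections \ref{sec:min}--\ref{sec:endpoint} we therefore \emph{assume that $G$ is simply connected}. Recall that $\pi_2(G)=0$ as well.

\section{Controlled gauges by minimization}\label{sec:min}

Let $n\ge4$, and let $\Omega$ be $M$ or a Euclidean ball. Call $A\in\LG(\Omega)$ \emph{minimal} if $\|A\|_{L^2}\le\|A^g\|_{L^2}$ for all $g\in W^{1,2}(\Omega,G)$. Every orbit contains a minimal form, by the direct method for $\int|dg+Ag|^2$. Varying by $g=e^{t\xi}$ and using $\langle A,[A,\xi]\rangle=0$ shows that minimal forms satisfy $d^*A=0$.

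\subsection{Local bounds}

\begin{lemma}\label{lem:local}
There is $q_1>2$ such that, for $A$ minimal and every ball $B\subset\Omega$ of radius $r$ (with $r\le r_0$ if $\Omega=M$),
\begin{align}
\fint_{\frac12B}|A|^2&\le Cr^{-2}+C\Big(\fint_B|F|^2\Big)^{1/2},\label{universal}\\
\Big(\fint_{\frac12B}|A|^{q_1}\Big)^{1/q_1}&\le C\Big(\fint_B|A|^2\Big)^{1/2}+C\Big(\fint_B|F|^2\Big)^{1/4}.\label{gehring}
\end{align}
\end{lemma}

\begin{proof}
We use the projection lemma of Hardt, Kinderlehrer and Lin (see \cite[\S6]{HL}). As $G$ is simply connected, every matrix-valued $v\in W^{1,2}$ on a ball with trace in $G$ admits a $G$-valued $w$ with the same trace and $\int|dw|^2\le C\int|dv|^2$.

By Lemma \ref{lem:radial}(a), $A=a^u$ on $B$ with $\|a\|_{L^2}\le Cr\|F\|_{L^2}$. Note that $\big||A|-|du|\big|\le|a|$. For $\frac12\le s<t\le1$ let $\chi$ be a cutoff between $sB$ and $tB$. Apply the projection lemma on $tB$ to $v=u-\chi(u-\bar u)$, where $\bar u=\fint_Bu$. Comparing $A$ with $A^{u^{-1}w}=a^w$ gives
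\[
\int_{sB}|du|^2\le C\int_{tB\setminus sB}|du|^2+\frac C{(t-s)^2r^2}\int_B|u-\bar u|^2+C\int_B|a|^2 .
\]
Hole filling and iteration \cite[Ch.~V]{G} remove the first term on the right. Thus
\begin{equation}\label{cacc}
\fint_{\frac12B}|A|^2\le Cr^{-2}\fint_B|u-\bar u|^2+Cr^2\fint_B|F|^2 .
\end{equation}
Apply this on balls of radius $\rho\le r/2$, with bounded overlap, whose halves cover $\frac12B$. Since $G$ is bounded, we get $\fint_{\frac12B}|A|^2\le C\rho^{-2}+C\rho^2\fint_B|F|^2$. The choice $\rho=\min\{r/2,(\fint_B|F|^2)^{-1/4}\}$ proves \eqref{universal}.

Next, with $\sigma=2n/(n+2)$,
\[
\fint_{\frac12B}|A|^2\le C\Big(\fint_B|A|^\sigma\Big)^{2/\sigma}+C\Big(\fint_B|F|^2\Big)^{1/2}.
\]
If $r^4\fint_B|F|^2\le1$ this follows from \eqref{cacc} and the Sobolev-Poincar\'e inequality. Otherwise it follows from \eqref{universal}. The same bound holds on each ball $B'\subset B$, and there the last term is at most $C\fint_{B'}\Phi^2$, where $\Phi=\MM(1_B|F|^2)^{1/4}$. The weak $(1,1)$ inequality gives $(\fint_B\Phi^3)^{1/3}\le C(\fint_B|F|^2)^{1/4}$. Gehring's lemma with right-hand side \cite[Ch.~V]{G} now gives \eqref{gehring} for some $q_1\in(2,3]$.
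\end{proof}

\subsection{The flat case}
By Lemma \ref{lem:radial}(a), a flat form on a ball equals $u^{-1}du$. It minimizes among gauges equal to $1$ on the boundary exactly when $u$ is an energy minimizing harmonic map. Only such gauges were used in Lemma \ref{lem:local}.

\begin{lemma}\label{lem:harm}
Let $u:B_1\to G$ be energy minimizing and let $2\le q<4$. Then $\|du\|_{L^q(B_{1/2})}\le C_q\|du\|_{L^2(B_1)}$. If $\|du\|_{L^2(B_1)}$ is below a constant depending on $n,G$, the same holds with $q=\infty$.
\end{lemma}

\begin{proof}
The last assertion is the $\epsilon$-regularity theorem of Schoen and Uhlenbeck. For it, and for the compactness and dimension reduction of minimizers, see \cite{SU,S}. It remains to bound $\|du\|_{L^q(B_{1/2})}$ by a constant. The interior energy is bounded by \eqref{universal}.

\step{1}{A $0$-homogeneous minimizer $\R^3\to G$ is constant.} This is due to Schoen and Uhlenbeck for $SU(2)$ and to Krantz \cite{K} in general. Here is a short proof. The map is the extension of a smooth harmonic map $\varphi:\mathbb S^2\to G$. Put $\alpha=\varphi^{-1}d\varphi$. Since
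\[
|\alpha^{\exp(t\xi)}|=\big|\alpha+t\,d\xi+\tfrac{t^2}2[\xi,d\xi]\big|+O(t^3),
\]
minimality gives $\int_{\R^3}|d\xi|^2+\langle\alpha,[\xi,d\xi]\rangle\ge0$. Take $\xi=\chi(|x|)\psi(x/|x|)$ with $\chi\in C_c^\infty(0,\infty)$. As $\inf\int r^2\chi'^2dr/\int\chi^2dr=\frac14$, we get
\begin{equation}\label{stab}
\int_{\mathbb S^2}|d\psi|^2+\langle\alpha,[\psi,d\psi]\rangle\ge-\frac14\int_{\mathbb S^2}|\psi|^2 .
\end{equation}
Because $d^*\alpha=0$, we can choose $\psi$ of mean zero with $\alpha=*d\psi$. In conformal coordinates $\alpha=-\psi_ydx+\psi_xdy$, and flatness reads $\psi_{xx}+\psi_{yy}+[\psi_x,\psi_y]=0$. Consequently
\[
\int\langle\alpha,[\psi,d\psi]\rangle=-2\int\langle\psi,[\psi_x,\psi_y]\rangle\,dx\,dy=-2\int|d\psi|^2 .
\]
The left side of \eqref{stab} is thus $-\int|d\psi|^2\le-2\int|\psi|^2$. Hence $\psi=0$ and $\alpha=0$.

\step{2}{Quantitative stratification.} Let $S_{\eta,r}$ be the set of $x\in B_{1/2}$ such that, for no $s\in[r,\frac1{16}]$, the map $u(x+s\,\cdot)$ is $\eta$-close in $L^2(B_1)$ to a $0$-homogeneous map invariant along an $(n-3)$-plane. Cheeger and Naber \cite{CN} prove that $|S_{\eta,r}|\le Cr^{4-\eta}$, with $C$ depending on $n,G,\eta$ and the energy bound.

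Let $\eta$ be small. By compactness of minimizers and Step 1, $\eta$-closeness at scale $s$ forces the hypothesis of $\epsilon$-regularity on $B(x,s/2)$. So $|du|\le C/r$ on $B_{1/2}\setminus S_{\eta,r}$. Taking also $\eta<4-q$ concludes the proof.
\end{proof}

\subsection{Comparison with the flat case}

\begin{lemma}\label{lem:compare}
Let $2<q_0<4$. There are $C_0,\tau_0>0$ such that for every $\kappa>0$ there is $\eta>0$ with the following property. Let $A$ be minimal, let $B\subset\Omega$ have radius $r$ (with $r\le\eta$ if $\Omega=M$), and suppose that for some $\lambda>0$
\[
\fint_B|A|^2\le\lambda^2,\qquad\fint_B|F|^2\le\eta\lambda^4 .
\]
Then there is $V\ge0$ with
\[
\fint_{\frac14B}(|A|-V)^2\le\kappa\lambda^2,\qquad\Big(\fint_{\frac14B}V^{q_0}\Big)^{1/q_0}\le C_0\lambda .
\]
If $r\lambda\le\tau_0$, we can require in addition that $V\le C_0\lambda$.
\end{lemma}

\begin{proof}
Fix $\kappa$ and take counterexamples with $\eta_j\to0$. Pull them back to $B_1$, where the rescaled metrics converge smoothly to the Euclidean one. Put $\tau_j=r_j\lambda_j$ and write the rescaled forms as $\tau_jb_j$. Then $\fint|b_j|^2\le1$, and the rescaled curvatures satisfy $\fint|F_j|^2\le\eta_j\tau_j^4$.

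If $\tau_j\to\infty$, then $b_j\to0$ in $L^2(B_{1/2})$ by \eqref{universal}, and $V=0$ works. So assume $\tau_j\to\tau<\infty$. By \eqref{gehring}, $b_j$ is bounded in $L^{q_1}(B_{1/2})$. Also
\[
d^*b_j=0,\qquad db_j=\tau_j^{-1}F_j-\tau_j\,b_j\wedge b_j ,
\]
so $b_j$ is bounded in $W^{1,q_1/2}_{\rm loc}(B_{1/2})$. A subsequence therefore converges strongly in $L^2(B_{1/2})$ to a form $b$ with $d^*b=0$ and $db+\tau\,b\wedge b=0$.

If $\tau=0$, then $b$ is harmonic. If $\tau>0$, then $\tau b=u^{-1}du$. For each fixed gauge $g$ equal to $1$ on $\partial B_{1/2}$, the inequality $\int|\tau_jb_j|^2\le\int|(\tau_jb_j)^g|^2$ passes to the limit. So $u$ is minimizing and Lemma \ref{lem:harm} applies. In both cases $\|b\|_{L^{q_0}(B_{1/4})}\le C$, and $\|b\|_{L^\infty(B_{1/4})}\le C$ if $\tau\le\tau_0$, where $C,\tau_0$ depend only on $n,G,q_0$. With $C_0$ chosen accordingly, $V=\lambda_j|b|$ works for large $j$, a contradiction.
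\end{proof}

\subsection{Proof of Theorem \ref{thm:coulomb}}
We follow the level set method of Caffarelli and Peral \cite{CP}. Let $A$ be minimal on $M$, put $q=2p$, and fix $q_0\in(q,4)$. For a large $T$, to be chosen, let $\eta$ correspond to $\kappa=T^{-q_0}$ in Lemma \ref{lem:compare}. Set
\[
O_\lambda=\{\MM(|A|^2)>\lambda^2\},\qquad\lambda_0=\Lambda(1+\|F\|_{L^2})^{1/2}.
\]
By \eqref{universal}, $\|A\|_{L^2}^2\le C(1+\|F\|_{L^2})$, so $|O_\lambda|\le C\Lambda^{-2}$ for $\lambda\ge\lambda_0$. Choose $\Lambda\ge1$ so large that, for such $\lambda$, all balls contained in $O_\lambda$ have radius at most $\eta/60$.

Vitali's lemma gives disjoint balls $B(x_i,\rho_i)\subset O_\lambda$, with $\rho_i=\dist(x_i,M\setminus O_\lambda)$, such that the balls $B^i=B(x_i,5\rho_i)$ cover $O_\lambda$. Each $B^i$ meets $M\setminus O_\lambda$. Hence $\fint_{12B^i}|A|^2\le\lambda^2$ and, once $T\ge C(M)$,
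\[
O_{T\lambda}\cap B^i\subset\{\MM(1_{3B^i}|A|^2)>T^2\lambda^2\}.
\]
If $\fint_{12B^i}|F|^2\le\eta\lambda^4$, then Lemma \ref{lem:compare} on $12B^i$ and the maximal inequalities give $|O_{T\lambda}\cap B^i|\le CT^{-q_0}|B^i|$. The remaining $B^i$ lie in $\{\MM(|F|^2)>\eta\lambda^4\}$. Summing,
\[
|O_{T\lambda}|\le C_1T^{-q_0}|O_\lambda|+C\eta^{-1}\lambda^{-4}\|F\|_{L^2}^2\qquad(\lambda\ge\lambda_0),
\]
with $C_1$ independent of $T$. Fix $T$ with $C_1T^{q-q_0}\le\frac12$. The numbers $m_k=T^{kq}|O_{T^k\lambda_0}|$ then satisfy $m_{k+1}\le\frac12m_k+CT^{k(q-4)}$. Thus $\sum m_k\le C$ and $\|A\|_{L^q}\le C\lambda_0$. The $W^{1,p}$ bound follows from $d^*A=0$ and $dA=F-A\wedge A$ by elliptic estimates. \qed

\subsection{Proof of Theorem \ref{thm:morrey}}
Take $A$ minimal on $B_1$. Lemma \ref{lem:radial}(a) gives $\|A\|_{L^2}\le C\epsilon$.

\step{1}{Smallness at all scales.} Use Lemma \ref{lem:compare} with $q_0=3$. Fix $\theta\le\frac14$ with $2C_0^2+2\le\theta^{-2}$, and take $\kappa=(4\theta)^n$. Let $\tau\le\tau_0$, and let $\epsilon_0$ be small in terms of $\tau$. If $r^2\fint_{B(x,r)}|A|^2\le\tau^2$, the lemma applies with $\lambda=\tau/r$ and gives the same inequality at radius $\theta r$. Starting from $r=\frac14$, we obtain
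\begin{equation}\label{small}
r^2\fint_{B(x,r)}|A|^2\le C\tau^2\qquad(x\in B_{3/4},\ r\le\tfrac14),
\end{equation}
with $C$ independent of $\tau$.

\step{2}{Improvement of the exponent.} Let $\rho(x)=(\frac34-|x|)_+$, and for $x\in B_{3/4}$ let $D=B(x,\rho(x)/4)$. Applying the fundamental solution of $d+d^*$ to a cutoff of $A$ gives, for almost every $x$,
\[
|A(x)|\le C\fint_D|A|+CI_1\big(1_D(|F|+|A|^2)\big)(x).
\]
Splitting $D$ into dyadic annuli gives Hedberg's inequality
\[
I_1(1_Df)(x)^2\le C\,\MM(1_Df)(x)\,\sup_{r\le\rho(x)/4}r^2\fint_{B(x,r)}f .
\]
By \eqref{small}, the function $Y=\rho^{2n}|A|^2$ therefore satisfies
\[
Y\le Y_0+C\tau^2\MM Y,\qquad Y_0:=C\epsilon\,\MM\big(1_{B_1}(\epsilon+|F|)\big).
\]
By \eqref{gehring}, $Y\in L^{q_1/2}(\R^n)$. The operator $\MM$ is bounded on this space and for the norm $\|\cdot\|_*$ \cite{CF}. Fix $\tau$ so small that $C\tau^2\MM$ has norm at most $\frac12$ on both. On iterating, the remainder tends to zero in $L^{q_1/2}$, so $Y\le\sum_{k\geq0}(C\tau^2\MM)^kY_0$. Hence $\|Y\|_*\le2\|Y_0\|_*\le C\epsilon^2$.

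It follows that $\|1_{B_{2/3}}(|A|+|dA|)\|_*\le C\epsilon$. Calder\'on-Zygmund operators are bounded for $\|\cdot\|_*$ \cite{CF}, which gives the bound on $\nabla A$ in $B_{1/2}$.

For a general group it remains to treat $A_\fz$. Subtract the exact form which minimizes its $L^2$ norm. The result is coclosed, and its norm is at most $C\epsilon$ by the Poincar\'e lemma. Step 2 then applies with no quadratic term. \qed

\section{Frames with $L^4$ covariant derivative}\label{sec:frames}

The topological obstruction to an $L^4$ bound disappears when $G$-valued gauges are replaced by maps into a Stiefel manifold, as in the theory of universal connections \cite{NR}. Put $m=N+8$ and $\mathbb V=\{X\in\R^{N\times m}:XX^T=1\}$.

\begin{proposition}\label{prop:frame}
For $A\in\LG(M^n)$ there is $\phi\in W^{1,2}(M^n,\mathbb V)$ with $\|\nabla_A\phi\|_{L^4}^2\le C(1+\|F\|_{L^2})$.
\end{proposition}

\begin{proof}
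Let $f=1+|F|/\epsilon$, where $\epsilon=\epsilon(M,G)\le1$ is fixed in Step 2, and let $H=(\MM f)^{1/2}$. Then $\|H\|_{L^4}^2\le C\|f\|_{L^2}$.

\step{1}{A partition of unity over scales.} For $k\ge0$ put $\ell_k=2^{-k}r_0$ and
\[
\delta_k(x)=\ell_k^{2-n}\int_M\Big(1+\frac{d(x,y)}{\ell_k}\Big)^{-n-1}f(y)\,dy,\qquad U_k=\sum_{j\ge k}\delta_j,\qquad J_k=\sum_{j\ge k}\frac{\delta_j}{\ell_j}.
\]
The form of the kernel gives, with constants independent of $\epsilon$,
\[
\delta_0\ge c_0>0,\qquad\delta_{k+1}\ge\delta_k/8,\qquad|d\delta_k|\le C\delta_k/\ell_k,\qquad\delta_k\le U_k\le C\ell_k^2H^2 .
\]
Thus $U_k\in W^{1,2}$ with $|dU_k|\le CJ_k$, $U_{k+1}\ge U_k/8$, and $U_k\downarrow0$ almost everywhere. Summing $\delta_j/\ell_j\le\min\{U_k/\ell_j,C\ell_jH^2\}$ over $j\ge k$ gives $J_k\le CU_k^{1/2}H$.

Call $k$ \emph{active} at $x$ if $c_0/32<U_k(x)<2c_0$. Almost every point has finitely many active indices, and
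\begin{equation}\label{active}
\ell_k^{-1}+J_k\le CH\quad\text{for active }k,\qquad\sum_{k\text{ active}}\delta_k\le2c_0 .
\end{equation}
Take $\chi\in C_c^\infty((c_0/32,2c_0),[0,1])$ equal to $1$ on $[c_0/16,c_0]$, and put $w_k=\delta_k^{1/2}\chi(U_k)$. The first $U_k$ which is at most $c_0$ is at least $c_0/8$. Telescoping $\delta_k=U_k-U_{k+1}$ from that index, and using \eqref{active}, we find
\begin{equation}\label{weights}
c_0/16\le\sum_kw_k^2\le2c_0,\qquad\sum_k|dw_k|^2\le CH^2 .
\end{equation}

\step{2}{Local sections.} For each $k$ cover $M$ by balls $B_{k,i}$ of radius $\ell_k$ with bounded overlap, and take $\psi_{k,i}\in C^\infty_c(B_{k,i})$ with $\sum_i\psi_{k,i}^2=1$ and $|d\psi_{k,i}|\le C/\ell_k$. Let $s_{k,i}$ be given by Lemma \ref{lem:radial}(b) on $B_{k,i}$. Comparing kernels gives
\[
|\nabla_As_{k,i}|\le C\epsilon J_k,\qquad\dist(s_{k,i},G)\le C\epsilon U_k .
\]
Fix $\epsilon$ so that this distance is at most $\frac12$ wherever $k$ is active. There $s_{k,i}s_{k,i}^T\ge\frac14$. By \eqref{active} and \eqref{weights}, the sections $t_{k,i}=w_k\psi_{k,i}s_{k,i}$ satisfy
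\begin{equation}\label{sections}
\sum t_{k,i}t_{k,i}^T\ge c,\qquad\sum|t_{k,i}|^2\le C,\qquad\sum|\nabla_At_{k,i}|^2\le CH^2\qquad\text{a.e.}
\end{equation}

\step{3}{A Gaussian combination.} Let $\xi_{k,i}$ be independent standard Gaussian $N\times m$ matrices. By \eqref{sections}, $\sum\|t_{k,i}\|^2_{W^{1,2}}<\infty$, so $\phi_0=\sum t_{k,i}\xi_{k,i}$ converges in $W^{1,2}$ in mean square. For almost every $x$ the matrix $\nabla_A\phi_0(x)$ is Gaussian, and so $\E|\nabla_A\phi_0(x)|^8\le CH(x)^8$.

Let $\sigma(X)=(\operatorname{tr}(XX^T)^{-1})^{-1/2}$, extended by $0$ where $X$ has rank less than $N$. This function is Lipschitz, smooth where positive, and comparable to the least singular value. Moreover $\sigma^{-2}=\sum_ad_a^{-2}$, where $d_a$ is the distance from row $a$ to the span of the other rows. For a standard Gaussian matrix $\xi$, each $d_a$ is distributed as the length of a Gaussian vector in $\R^9$, so $\E\,\sigma(\xi)^{-8}<\infty$. By \eqref{sections}, $\phi_0(x)$ has the law of $\Sigma^{1/2}\xi$ with $\Sigma\ge c$. Hence $\E\,\sigma(\phi_0(x))^{-8}\le C$. By Cauchy-Schwarz and Fubini, some realization has $\sigma(\phi_0)>0$ almost everywhere and
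\[
\int_M|\nabla_A\phi_0|^4\,\sigma(\phi_0)^{-4}\le C\int_MH^4 .
\]

Put $\Pi(X)=(XX^T)^{-1/2}X$ and $\phi=\Pi(\phi_0)$. The map $\Pi$ commutes with left multiplication by $G$, and the singular value decomposition shows $|D\Pi|\le C/\sigma$. Let $\beta$ be smooth, zero near $0$ and equal to $1$ on $[1,\infty)$. The maps $\Pi_t=\beta(\sigma/t)\Pi$ are smooth, Lipschitz and equivariant, and $|D\Pi_t|\le C/\sigma$ uniformly in $t$. Equivariance gives $\nabla_A\Pi_t(\phi_0)=D\Pi_t(\phi_0)\nabla_A\phi_0$. Letting $t\to0$, we get $\phi\in W^{1,2}$ and $|\nabla_A\phi|\le C|\nabla_A\phi_0|/\sigma(\phi_0)$.
\end{proof}

\section{The endpoint estimate}\label{sec:endpoint}

\subsection{A weak-type projection lemma}
Averaging over constant translations, as in \cite{HL}, bounds $H/\dist(u+a,S)$ in $L^q$ for $q<4$ when $S$ has codimension $4$. To reach the endpoint we first perturb $u$ so that the images of the measure $H^4dx$ have densities with some Sobolev regularity. The Fourier computation is modelled on Kaufman's proof of the projection theorem \cite{Ka}. This is where $n\ge5$ is needed.

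\begin{lemma}\label{lem:proj}
Let $n\ge5$, let $\eta>0$, and let $S\subset\R^L$ be a finite union of affine subspaces of codimension $4$. For every measurable $u:M^n\to\R^L$ and every $0\le H\in L^4(M^n)$ there is $\zeta\in W^{1,4}(M^n,\R^L)$ with $|\zeta|\le\eta$, $u+\zeta\notin S$ almost everywhere, and
\[
\left\|\frac{H+|d\zeta|}{\dist(u+\zeta,S)}\right\|_{L^{4,\infty}}\le C(M,S,\eta)\,(1+\|H\|_{L^4}).
\]
\end{lemma}

\begin{proof}
Replacing $H$ by $(1+H)/\|1+H\|_{L^4}$, we may assume that $H>0$ and that $\nu=H^4dx$ is a probability measure. We must then bound the left side by a constant. Put $W=\MM(H^4)^{1/n}$, so that $|\{W>t\}|\le Ct^{-n}$.

\step{1}{The random perturbation.} For $j\ge1$ let $r_j(x)$ be the least $r$ with $\nu(\overline B(x,r))\ge2^{-j}$. This function is positive and $1$-Lipschitz, and $1/r_j\le C2^{j/n}W$. Take a maximal disjoint family of balls $D_{j,i}=B(x_{j,i},r_j(x_{j,i})/100)$. The balls $5D_{j,i}$ cover $M$, and the balls $10D_{j,i}$ have bounded overlap. Let $\psi_{j,i}$ be a cutoff between them, with $|d\psi_{j,i}|\le C/r_j$. Define
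\[
\zeta_0=\sum_{j\ge1}2^{-2j/9}\sum_i\psi_{j,i}\,\xi_{j,i},\qquad\zeta=\zeta_0+a .
\]
Here the vectors $a,\xi_{j,i}\in\R^L$ are independent and $a$ is uniform in the ball of radius $\eta/2$. The $\xi_{j,i}$ have a fixed smooth density, supported so close to $0$ that $|\zeta_0|\le\eta/2$. Since $\frac29>\frac15\ge\frac1n$, every realization satisfies $|d\zeta|\le CW\in L^4$.

Fix one of the subspaces and write it as $\{\pi=y_0\}$, with $\pi:\R^L\to\R^4$ an orthogonal projection. The distance from $u+\zeta$ to it is $|v-z|$, where $v=\pi(u+\zeta_0)-y_0$ and $z=-\pi a$. The vector $z$ is independent of $v$ and has a bounded density. By a union bound over the subspaces, it suffices to prove
\begin{equation}\label{goal}
\mathbb P\Big(\big\|K/|v-z|\big\|^4_{L^{4,\infty}}>t\Big)\le C/t\qquad\text{for }K=H\text{ and for }K=W.
\end{equation}
For $k\in\mathbb Z$ let $E_k=\{2^{k-1}<K\le2^k\}$, and let $\mu_k$ be the image under $v$ of $1_{E_k}K^4dx$. For all $l\in\mathbb Z$,
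\begin{equation}\label{levels}
2^{4l}\,\big|\{K>2^l|v-z|\}\big|\le16\sum_k2^{4(l-k)}\mu_k\big(B(z,2^{k-l})\big).
\end{equation}

\step{2}{The case $K=W$.} Since $n\ge5$, the mass of $\mu_k$ is at most $C2^{-|k|}$. The right side of \eqref{levels} is at most $C\sum_k\MM\mu_k(z)$. The weak $(1,1)$ inequality in $\R^4$ gives $\mathbb P(\MM\mu_k(z)>t2^{-|k|/2})\le C2^{-|k|/2}/t$. Summing over $k$ proves \eqref{goal}.

\step{3}{The case $K=H$: regularity of the image measures.} For $x\ne y$ let $b(x,y)=\nu(\overline B(x,d(x,y)))$, and let $j\ge1$ be the least integer with $2^{-j}\le b(x,y)$. Then $2^{-j}\ge b(x,y)/2$ and $d(x,y)\ge r_j(x)$. So for some $i$ we have $\psi_{j,i}(x)=1$ and $\psi_{j,i}(y)=0$. Integrating first in $\xi_{j,i}$, whose density is smooth, gives
\[
\big|\E\,e^{\mathrm i\omega\cdot(v(x)-v(y))}\big|\le C\big(1+b(x,y)^{2/9}|\omega|\big)^{-5}\qquad(\omega\in\R^4).
\]
Now $\frac29(4+\frac14)=\frac{17}{18}<1$, and $\nu\{y:b(x,y)\le t\}\le t$ for every $x$. Therefore
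\[
\E\int_{\R^4}(1+|\omega|)^{1/4}|\widehat{\mu_k}(\omega)|^2d\omega\le C\iint_{E_k\times E_k}b^{-17/18}\,d\nu\,d\nu\le C\nu(E_k).
\]
Almost surely, then, each $\mu_k$ has a density $p_k$, and
\begin{equation}\label{densities}
\sum_k\|p_k\|_{L^1}=1,\qquad\E\sum_k\|p_k\|^2_{W^{1/8,2}}\le C .
\end{equation}

\step{4}{The case $K=H$: a bound uniform in the level.} Let $T_i$ denote averaging over balls of radius $2^{-i}$. In \eqref{levels} the terms with $k\ge l$ contribute at most $16$. The others contribute a constant times
\[
\sum_{i\ge1}T_ip_{l-i}(z)\le\sum_kp_k(z)+\sum_{i\ge1}\Big(\sum_k|T_ip_k-p_k|^2(z)\Big)^{1/2}.
\]
The right side does not depend on $l$. By Plancherel's theorem, $\|T_ip-p\|_{L^2}\le C2^{-i/8}\|p\|_{W^{1/8,2}}$. Since $z$ has a bounded density, \eqref{densities} shows that the right side has bounded expectation. Markov's inequality gives \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:endpoint}}
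The group $G$ acts freely on $\mathbb V$ from the left. Let $p:\mathbb V\to Q=G\backslash\mathbb V$ be the resulting principal bundle, and embed the closed manifold $Q$ in some $\R^L$. Take $\phi$ from Proposition \ref{prop:frame} and put $u=p\circ\phi$. Since $A\phi$ is tangent to the orbits, $|du|\le C|\nabla_A\phi|$. We construct a second lift of $u$, whose ordinary derivative is controlled.

\step{1}{A section over a $3$-skeleton.} Fix $\eta>0$ so small that the following two maps are smooth:
\begin{itemize}
\item the nearest point projection $\pi_Q$, on the $5\eta$-neighbourhood of $Q$;
\item the parallel transport $\mathcal T(y,X)\in p^{-1}(y)$ of $X$ along the short geodesic from $p(X)$ to $y\in Q$, for a fixed smooth connection and $|y-p(X)|<5\eta$.
\end{itemize}
Take a grid of cubes of diameter $\eta$ in $\R^L$, and keep the closed cubes which meet $\{\dist(\cdot,Q)\le\eta\}$. Let $Y$ be their $3$-skeleton. Since $\pi_0(G)$, $\pi_1(G)$ and $\pi_2(G)$ vanish, $\pi_Q^*\mathbb V$ has a continuous section over $Y$, hence a smooth one near $Y$. This gives a Lipschitz map $e:Y\to\mathbb V$ with $p\circ e=\pi_Q$.

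\step{2}{Retraction onto the skeleton.} Let $S$ be the union of the coordinate planes of codimension $4$ through the centres of these cubes. We use a retraction of Federer-Fleming type. Identify a cube with $[-1,1]^L$ and let $t(z)$ be the fourth smallest of $|z_1|,\dots,|z_L|$. Set
\[
\mathcal R(z)_i=\max\{-1,\min\{1,z_i/t(z)\}\}.
\]
At most three coordinates of $\mathcal R(z)$ lie in $(-1,1)$, so $\mathcal R(z)\in Y$. The definitions agree on common faces. Off $S$ the map $\mathcal R$ is locally Lipschitz, with $|\mathcal R(z)-z|\le\eta$ and $|D\mathcal R|\le C/\dist(\cdot,S)$.

\step{3}{The gauge.} Take $\zeta$ from Lemma \ref{lem:proj} with $H=|du|$, and set
\[
\tilde\phi=\mathcal T\big(u,\,e(\mathcal R(u+\zeta))\big).
\]
Then $p\circ\tilde\phi=u$. Multiplying by $\beta(\dist(u+\zeta,S)/t)$ and letting $t\to0$, as in Section \ref{sec:frames}, shows that $\tilde\phi\in W^{1,2}$ and
\[
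|d\tilde\phi|\le C\,\frac{|du|+|d\zeta|}{\dist(u+\zeta,S)} .
\]
Thus $\|d\tilde\phi\|_{L^{4,\infty}}\le C(1+\|\nabla_A\phi\|_{L^4})$. The two lifts satisfy $\phi=g\tilde\phi$ with $g=\phi\tilde\phi^T\in W^{1,2}(M,G)$. Finally $\nabla_A\phi=g(d\tilde\phi+A^g\tilde\phi)$, so
\[
|A^g|\le|\nabla_A\phi|+|d\tilde\phi| .
\]
Together with Proposition \ref{prop:frame} and \eqref{centre}, this proves \eqref{endpoint}. \qed

\section{Compactness and regularity of weak connections}\label{sec:cpt}
From now on $G$ is again any compact connected group.

\subsection{Proof of Theorem \ref{thm:main}}

\step{1}{The slicing condition.} Let $A\in\LG(M^n)$ and $f\in C^\infty(M^n,\R^{n-4})$. By the coarea formula, a subsequence of \eqref{approx} converges in the same sense on almost every regular level set $\Sigma$, and $A,F\in L^2(\Sigma)$. So $\iota_\Sigma^*A$ belongs to $\LG(\Sigma)$ and has curvature $\iota_\Sigma^*F$. In dimension $4$ the norm $\|\cdot\|_*$ is the $L^2$ norm, so the curvature is small on small coordinate balls. Theorem \ref{thm:morrey} supplies local gauges in which $\iota_\Sigma^*A$ is $W^{1,2}$. This proves (i).

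\step{2}{Compactness.} Use the gauges of Theorem \ref{thm:coulomb}, which also satisfy \eqref{centre}. The forms $A_j^{g_j}$ are bounded in $W^{1,p}$ for all $p<2$ and in $L^q$ for all $q<q_G$. Rellich's theorem and interpolation give the stated convergence of a subsequence. Since $q_G>2$, the quadratic terms converge in $L^1$. The curvatures thus converge to $F_A$ in distributions, and they are bounded in $L^2$. This proves (ii).

\step{3}{Optimality when $\fs\ne0$.} Take a nontrivial homomorphism $\mathbb S^3=SU(2)\to G$. It is not null-homotopic, because it pulls the Cartan $3$-form back to a nonzero multiple of the volume form. Let $\gamma$ be its $0$-homogeneous extension to the unit ball $\mathbb B^4$. Let $\chi$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $j\ge2$ put
\[
A_j=\chi(j|x|)\,\gamma^{-1}d\gamma=a_j^\gamma,\qquad a_j=(\chi(j|x|)-1)\,d\gamma\,\gamma^{-1}.
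\]
The form $a_j$ is smooth, and the energy does not depend on $j$. Embed $\mathbb S^{n-4}\times\overline{\mathbb B^4}$ in $M$, pull $A_j$ back to it, and extend by zero. This gives a sequence of bounded energy in $\LG(M)$.

Let $g$ be any gauge. Consider a slice $\mathbb B^4$ on which $g\in W^{1,2}$ and $A_j^g=a_j^{\gamma g}\in L^4$. Then $\gamma g\in W^{1,4}(\mathbb B^4,G)$. Smooth maps are dense in this critical space, so $\gamma g$ is null-homotopic on almost every sphere $\partial B_r$. Hence $g$ is not, and Morrey's embedding gives $\int_{\partial B_r}|dg|^4\ge c/r$. For $|x|>1/j$ we have $|A^g_j|=|dg|$. So on almost every slice
\[
\int_{\mathbb B^4}|A_j^g|^4\ge c\log j .
\]
No subsequence is therefore bounded in $L^4(M)$, in any gauges. Since $W^{1,2}(\mathbb B^4)\subset L^4(\mathbb B^4)$, none is bounded in $W^{1,2}(M)$ either.

\step{4}{Optimality when $\fz\ne0$.} Take a $\fz$-valued form $a\in C_c^\infty(B_1)$ with $da\ne0$. In a chart, let $A_j$ have coefficients $j^{(n-2)/2}a(jx)$. The energies are bounded. In any gauge $d(A_j^g)_\fz=dA_j$. Testing this against a rescaled fixed form gives $\|A_j^g\|_{L^{2n/(n-2)}(B_{1/j})}\ge c$. This excludes convergence in $L^{2n/(n-2)}$ and completes (iii). \qed

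\begin{rmk}[Growth in the energy]\label{rmk:growth}
Let $G\neq\{1\}$ be semisimple and let $a\in C_c^\infty(B_1)$ be non-flat. The infimum of $\|a^g\|_{L^2(B_1)}$ is attained, hence positive. Place about $k^n$ disjoint copies of $a$, pulled back to balls of radius $1/k$, in a chart of $M$. The resulting $A$ has $\|F_A\|_{L^2}\le Ck^2$, while $\|A^g\|_{L^2}^2\ge ck^2$ for all $g$. So the right side of \eqref{endpoint} cannot be replaced by a function growing sublinearly in $\|F_A\|_{L^2}$.
\end{rmk}

\subsection{Proof of Corollary \ref{cor:reg}}
Given Theorem \ref{thm:morrey}, the argument follows \cite{MR,TT}. Stationarity implies that $r^{4-n}\int_{B(x,r)}|F|^2$ is nondecreasing in $r$ \cite{P}. The set where its limit as $r\to0$ is at least a small constant $\epsilon_1$ is relatively closed. It is $\mathcal H^{n-4}$-null because $|F|^2\in L^1$.

Near any other point, monotonicity makes the Morrey norm of $F$ small, and we pass to the gauge of Theorem \ref{thm:morrey}. The Yang-Mills equation is preserved, because it extends to compactly supported test forms in $W^{1,2}\cap L^\infty$, a class invariant under conjugation by gauges. In the new gauge
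\[
|\Delta A|\le C(|A||\nabla A|+|A|^3).
\]
For a ball $B$ put $\mathcal N(B)=\|1_B\nabla A\|_*+\||1_BA|^2\|_*^{1/2}$, which is small. We use Adams' theorem \cite{A}: for $1<p<\lambda/\alpha$ and $\lambda\le n$, the operator $I_\alpha$ is bounded from the norm $\sup_{x,r}(r^{\lambda-n}\int_{B(x,r)}|f|^p)^{1/p}$ to the same norm with exponent $q$, where $1/q=1/p-\alpha/\lambda$.

Take $\lambda=4$ and $p=\frac43$. Then the Newtonian potential of $1_B\Delta A$ contributes at most $C\mathcal N(B)^2$ to $\mathcal N$. The rest of $A$ is harmonic in $B$. Hence
\[
\mathcal N(\theta B)\le C\theta\,\mathcal N(B)+C\mathcal N(B)^2\le\tfrac12\mathcal N(B)
\]
for $\theta$ and $\epsilon_1$ small. Iteration gives, locally, $\int_{B(x,r)}|\nabla A|^2+|A|^4\le Cr^{n-\lambda}$ for some $\lambda<4$. With this $\lambda$, Adams' theorem improves the exponents $(q,q/2)$ of $(A,\nabla A)$ according to $1/q\mapsto3/q-2/\lambda$. Starting from $q=4>\lambda$, finitely many steps show that $A$ is locally bounded. Smoothness follows by linear elliptic theory. \qed

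\end{document}
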